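\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rem}[tm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\omax}{\omega^{\max}}
\newcommand{\vr}{\varrho}
\newcommand{\Ev}{\mathbf E}
\newcommand{\Pv}{\mathbf P}
\newcommand{\Vv}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Dc}{\mathcal D}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title{The dynamical exponent $3/2$ for deposition models and driven lattice gases on a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
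We study conservative particle systems on a ring of $N$ sites, at densities where the second derivative of the flux is not zero. For a class of attractive nearest neighbor deposition models that includes zero range and misanthrope processes, the total variation mixing time lies between $cN^{3/2}$ and $CN^{3/2}\log^3N$. This proves a conjecture of Jara for that class. The same bounds hold for the $L^2$ relaxation time of every nondegenerate finite range exclusion process with speed change that preserves the Bernoulli measures, attractive or not. In both classes the variance of the current per unit time has exact order $N^{-1/2}$. The proofs use neither exact solvability nor microscopic concavity.
\end{abstract}

\section{Introduction}

A driven conservative system on a ring of $N$ sites is expected to forget its initial state in a time of order $N^{3/2}$. The number $3/2$ is the dynamical exponent of the Kardar--Parisi--Zhang (KPZ) class. On $\Zb$ the same exponent appears in the $t^{2/3}$ spread of a second class particle.

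Bal\'azs and Sepp\"al\"ainen \cite{BS07} tied the variance of the current to the second class particle in a large class of deposition models, in order to carry these exponents beyond the asymmetric simple exclusion process (ASEP). On $\Zb$ their formulas lead to the $t^{2/3}$ law for ASEP \cite{BS10}, and for models with a coupling property called microscopic concavity \cite{BKS}.

On the ring, the exponent has been reached through exact solutions. The Bethe ansatz predicts a spectral gap of order $N^{-3/2}$ for ASEP (Gwa and Spohn \cite{GS}, Kim \cite{Kim}). The variance of the current per unit time has order $N^{-1/2}$ for ASEP \cite{DEM,DM} and for the KPZ equation \cite{DGK}. Limit laws on the time scale $N^{3/2}$ were found by Baik and Liu \cite{BL} for the totally asymmetric process, and by Aggarwal, Corwin and Schmid \cite{ACS} for ASEP.

The work closest to ours is that of Schmid and Sly \cite{SS}. Using periodic last passage percolation, they proved that the totally asymmetric simple exclusion process at positive density has mixing time of order $N^{3/2}$. They also record a conjecture of Jara \cite[Section 1.4]{SS}: the mixing time should be $N^{3/2}$, up to powers of $\log N$, for any reasonable local conservative dynamics whose flux has a nonzero second derivative.

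We prove this conjecture for the models of \cite{BS07} with occupation numbers bounded below and rates of polynomial growth. We then drop attractivity, and obtain the same exponent for the relaxation time of general driven lattice gases. As in \cite{BS07}, the argument rests on a connection between current fluctuations and second class particles. No solvable model is used, even for comparison.

{\bf Notation.} An arc is a set of consecutive sites of $\Zb_N=\Zb/N\Zb$. Configurations are extended periodically to $\Zb$. We write $\osc=\max-\min$. The positive constants $c$ and $C$ may change from line to line, and $N$ is always large.

\subsection{The models}

Let $I=\{z\in\Zb:0\le z\le\omax\}$ with $1\le\omax\le\infty$. The state space is the finite set
\[
\Omega_K=\Bigl\{\om\in I^{\Zb_N}:\ \sum_i\om_i=K\Bigr\},
\]
and $\vr=K/N$ is the density. We treat two classes of dynamics.

{\bf Deposition models} \cite{BS07,CT}. A particle jumps from $i$ to $i+1$ with rate $p(\om_i,\om_{i+1})$, and from $i+1$ to $i$ with rate $q(\om_i,\om_{i+1})$. The assumptions are as follows.
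\begin{itemize}
\item Jumps out of an empty site or into a full site have rate zero. In all other cases $p$ is positive, and $q$ is either positive or identically zero.
\item (Attractivity.) The rate $p$ is nondecreasing in its first argument and nonincreasing in its second. The opposite holds for $q$.
\item The sum $S=p+q$ satisfies
\[
S(x,y)+S(y,z)+S(z,x)=S(x,z)+S(z,y)+S(y,x).
\]
Moreover $p(y,z)=s_p(y,z+1)f(y)$ and $q(y,z)=s_q(y+1,z)f(z)$, with symmetric functions $s_p,s_q$ and a nondecreasing $f$ with $f(0)=0$.
\item If $\omax=\infty$, the rates grow at most polynomially.
\end{itemize}
The microscopic flux is $r=p(\om_1,\om_2)-q(\om_1,\om_2)$, and we set $\ell=2$.

{\bf Lattice gases.} Here $I=\{0,1\}$. Fix $\ell\ge2$ and rates $Q(\alpha,\beta)\ge0$ for distinct $\alpha,\beta\in\{0,1\}^\ell$ with the same number of particles. In every window of $\ell$ consecutive sites, $\alpha$ is replaced by $\beta$ with rate $Q(\alpha,\beta)$. There are two assumptions.
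\begin{itemize}
\item The uniform distribution on $\Omega_K$ is stationary, for all large $N$ and all $K$.
\item (Nondegeneracy.) There is an $\ell'$ such that any exchange of two neighboring occupation variables is a composition of at most $\ell'$ moves within distance $\ell'$, each of which has positive rate in at least one direction.
\end{itemize}
No monotonicity is assumed. The microscopic flux is the function
\[
r(\alpha)=\sum_\beta Q(\alpha,\beta)\sum_{i=1}^\ell i\,(\beta_i-\alpha_i)
\]
of the window $\alpha=(\om_1,\dots,\om_\ell)$.

\subsection{Stationary distributions and heights}

For $0<\vr<\omax$ let $\mu=\mu^\vr$ be the distribution with mean $\vr$ of the form
\[
\mu(z)\propto\frac{e^{\theta z}}{f(1)\cdots f(z)}.
\]
For lattice gases it is the Bernoulli distribution. Write $\Pv^\vr$ and $\Ev^\vr$ for the product measure. Conditioning it on $\Omega_K$ gives a stationary distribution $\pi=\pi_K$. For deposition models this is the computation of \cite{CT} and \cite[Section 3]{BS07}, carried out on the ring. The chain is irreducible, because $\pi$ has full support and the graph of transitions is connected. The hydrodynamic flux is the analytic function
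\[
H(\vr)=\Ev^\vr r .
\]

A height function of $\om$ is a map $h:\Zb\to\Zb$ with $\om_i=h_{i-1}-h_i$. When a particle crosses the edge $(i,i+1)$ to the right, the columns $i+N\Zb$ grow by one. When it crosses to the left, they drop by one. Thus $J(t)=h_0(t)-h_0(0)$ is the time-integrated current. We use $L$ and $P_t$ for the generator and semigroup of both $\om(t)$ and $h(t)$.

Put $\wt h_i=h_i+\vr i$. This is periodic, and we write $\bar h$ for its average over a period. For $\om,\om'\in\Omega_K$ with heights $h,h'$, let
\[
\|\om\|=\osc\wt h,\qquad \Delta(\om,\om')=\osc(h-h')=\max_{\text{arcs }A}\Bigl|\sum_{i\in A}(\om_i-\om_i')\Bigr|.
\]
Both are at most $K$, and $\Delta(\om,\om')\le\|\om\|+\|\om'\|$. Finally, $\wt\pi$ is the infinite measure that gives mass $\pi(\om)$ to each height function of $\om$. It is invariant for $h(t)$.

\subsection{Examples}

\begin{enumerate}
\item {\bf Zero range processes} have $p(y,z)=\mathsf pf(y)$ and $q(y,z)=\mathsf qf(z)$ with constants $\mathsf p>\mathsf q\ge0$. Here $H=(\mathsf p-\mathsf q)e^{\theta}$, which is affine in $\vr$ only if $f$ is linear. For every other nondecreasing $f$ of polynomial growth, $H''$ vanishes at most at isolated densities.
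\item {\bf Generalized exclusion processes} are the deposition models with $\omax<\infty$. They include ASEP and, after a shift of $I$, the particle-antiparticle process of \cite{BS07}.
\item {\bf A lattice gas that is not attractive.} Let a particle jump from $i$ to an empty site $i+1$ with rate $1+a(\om_{i-1}+\om_{i+2})$, where $a>-1/2$ and $a\ne0$. Then $H(\vr)=\vr(1-\vr)(1+2a\vr)$.
\end{enumerate}

\section{Results}

Fix a compact interval $\mathcal R\subset(0,\omax)$ on which $H''\ne0$, and let $K/N\in\mathcal R$. The constants in the theorems depend only on the model and on $\mathcal R$. Define
\begin{align*}
\tmix&=\inf\Bigl\{t:\ \max_{\om}\|P_t(\om,\cdot)-\pi\|_{\mathrm{TV}}\le\tfrac14\Bigr\},\\
\trel&=\inf\Bigl\{t:\ \|P_t-\pi\|_{L^2(\pi)\to L^2(\pi)}\le\tfrac12\Bigr\}.
\end{align*}
At time $4\tmix$ the total variation distance is at most $1/16$ \cite[Section 4.5]{LP}. The norms of $P_t-\pi$ on $L^\infty$ and $L^1$ are then at most $1/8$ and $2$. By interpolation,
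\begin{equation}\label{eq:relmix}
\trel\le4\tmix .
\end{equation}

\begin{tm}\label{tm:mix}
For every deposition model,
\[
cN^{3/2}\le\trel\le4\tmix\le CN^{3/2}\log^3N .
\]
\end{tm}

\begin{tm}\label{tm:rel}
For every lattice gas,
\[
cN^{3/2}\le\trel\le CN^{3/2}\log^3N .
\]
\end{tm}

\begin{tm}\label{tm:var}
For every deposition model and every lattice gas in equilibrium, the limit $\sigma^2=\lim_{t\to\infty}\Vv(J(t))/t$ satisfies
\[
cN^{-1/2}\le\sigma^2\le CN^{-1/2}.
\]
\end{tm}

Since $\|P_t-\pi\|_{L^2\to L^2}\le2^{-\lfloor t/\trel\rfloor}$, the first two theorems have the following consequence.

\begin{cor}
In both classes $\tmix\ge cN^{3/2}$, and every nonzero eigenvalue of $L$ has real part at most $-cN^{-3/2}\log^{-3}N$. An initial distribution with density $\varphi$ with respect to $\pi$ is within $1/4$ of $\pi$ in total variation by time $CN^{3/2}\log^3N\cdot(1+\log\|\varphi\|_2)$.
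\end{cor}

\begin{rem}
We do not remove the factor $\log^3N$. For lattice gases, the upper bound in Jara's conjecture is obtained for $\trel$, and we do not prove it for the worst-case time $\tmix$. The bricklayers' models of \cite{BS07} have an infinite state space on the ring and are not treated.
\end{rem}

Sections \ref{sc:eq}--\ref{sc:coal} deal with attractive systems. Section \ref{sc:eq} attaches such a system to every lattice gas. The upper bound on $\sigma^2$ is proved in Section \ref{sc:up}, by an integration by parts with the weights of \cite[Theorem 2.2]{BS07}.

In Section \ref{sc:2nd} we show that height profiles merge, up to $\varepsilon N^{1/2}$, in a time of order $N^{3/2}$. As in \cite{BS10,BKS}, curvature enters through a comparison of nearby densities. We combine this with the fact that opposite discrepancies cannot pass each other, which is familiar from \cite{Li} and from Sturm's theorem for parabolic equations \cite{An}. Section \ref{sc:low} deduces the lower bounds, using the correlation inequality of Harris \cite{Ha}.

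Section \ref{sc:coal} turns approximate merging into exact coalescence. It uses height-dependent clocks and a martingale, in the spirit of Lacoin's work on symmetric exclusion \cite{La}. The main step there is to stack many copies of a small gap into a large one. Section \ref{sc:gas} transfers the results to lattice gases by a Dirichlet form comparison of the kind used in \cite{Se,QV,QS}.

\section{Equilibrium and the basic coupling}\label{sc:eq}

\subsection{Equilibrium estimates}

In the next lemma $\vr$ ranges over a compact subinterval of $(0,\omax)$. The function $\phi$ depends on $\ell$ consecutive occupation variables and has polynomial growth, and $\phi_x$ denotes its translate by $x$.

\begin{lm}\label{lm:eq}
(a) Suppose $\Ev^\vr\phi=0$. Under $\pi_K$ and under $\pi_{K-1}$, for every arc $A$,
\[
\Bigl\|\max_{\text{\rm arcs }A'\subset A}\Bigl|\sum_{x\in A'}\phi_x\Bigr|\Bigr\|_4\le C|A|^{1/2},
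\]
where $C$ depends on $\phi$ only through $\ell$ and the growth bound. In particular $\pi(\|\om\|^4)\le CN^2$.

(b) For fixed $\phi$ there is a smooth function $\phi^{(1)}$ such that
\[
\pi_K(\phi)=\Ev^\vr\phi+N^{-1}\phi^{(1)}(\vr)+O(N^{-3/2}).
\]

(c) If $C_1$ is large enough and $R=C_1(N\log N)^{1/2}$, then the stationary process satisfies
\[
\Pv\Bigl\{\sup_{s\le N^2}\|\om(s)\|>R\Bigr\}\le N^{-20}.
\]
\end{lm}

\begin{proof}
By the local limit theorem \cite[Chapter VII]{Pe}, a sum of $n$ occupation variables takes any given value with $\Pv^\vr$-probability at most $Cn^{-1/2}$. For $n=N$, the values $K-1$ and $K$ have probability at least $cN^{-1/2}$. So the marginals of $\pi_K$ and $\pi_{K-1}$ on an arc of at most $3N/4$ sites have bounded density with respect to $\Pv^\vr$. For (a), cut $A$ in two and split each sum into $\ell$ sums of independent terms. Then apply the inequalities of Doob and Rosenthal.

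For (b), let $u(s)=\Ev^\vr e^{is(\om_1-\vr)}$ and $u_\phi(s)=\Ev^\vr[\phi\,e^{is\sum_j(\om_j-\vr)}]$, where $j$ runs over the $\ell$ sites on which $\phi$ depends. Fourier inversion gives
\[
\pi_K(\phi)=\int u^{N-\ell}u_\phi\,ds\Big/\int u^N\,ds ,
\]
with integrals over one period centered at $0$. The functions are smooth in $(s,\vr)$, and $|u(s)|\le e^{-cs^2}$ on that period. Laplace's method at $s=0$ gives the expansion.

For (c), Chernoff's bound under $\Pv^\vr$ and a union bound over arcs give
\[
\pi\{\|\om\|>R\}\le CN^{5/2}N^{-cC_1^2}.
\]
In equilibrium the expected numbers of entries to and exits from this set are equal. The total jump rate is at most $N^C$, so the claim follows.
\end{proof}

From now on $R$ is as in (c).

\subsection{The attractive companion of a lattice gas}

In a \emph{block update} of a window, we draw an ordering of its $\ell$ sites from a fixed distribution. If the window holds $k$ particles, we move them to the first $k$ sites of that ordering.

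Regard $Q$ as a matrix on $\{0,1\}^\ell$ with zero row sums. Let $\Pi$ be the stochastic matrix that resamples a window uniformly, given its number of particles.

\begin{lm}\label{lm:comp}
If $\lambda$ is large, then $\Pi+\lambda^{-1}\Pi Q$ is the transition matrix of a block update.
\end{lm}

\begin{proof}
The uniform distribution on orderings gives $\Pi$. Suppose $\beta$ and $\beta'$ have $k$ particles and differ in the position of one particle. List their common sites first, and then the two differing sites in either order. This gives two orderings whose initial segments differ only at length $k$. Moving a small weight between them changes the output distribution for $k$ particles by a multiple of $\delta_\beta-\delta_{\beta'}$, and changes nothing else.

These differences span the functions with zero sum on each $k$-particle sector. The rows of $\Pi Q$ depend only on the number of particles and have zero sum. Since every ordering starts with positive weight, the claim follows for large $\lambda$.
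\end{proof}

Fix such a $\lambda$. The \emph{companion} of the lattice gas performs these block updates with rate $\lambda$ in each window. In addition it performs symmetric nearest neighbor exclusion with rate $\Lambda$. The large constant $\Lambda$ is chosen in Section \ref{sc:low}. Thus the companion is the lattice gas with matrix
\[
Q'=\Pi Q+\lambda(\Pi-\mathrm{Id})+\Lambda Q^{\mathrm{sym}},
\]
where $Q^{\mathrm{sym}}$ generates the exchange of the first two variables. Since $\Pi$ is doubly stochastic,
\begin{equation}\label{eq:zero}
Q'-Q\ \text{ has zero row sums and zero column sums.}
\end{equation}
It also conserves the number of particles. Consequently the companion has the same stationary distributions $\pi_K$ and the same flux $H$.

By a \emph{monotone system} we mean a deposition model or a companion. Its transitions are \emph{column updates}, which follow the rules of a deposition model, and possibly block updates. Let
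\[
\Gamma(u,u')(h)=\sum_{h'}L(h,h')\,[u(h')-u(h)]\,[u'(h')-u'(h)],\qquad\Gamma u=\Gamma(u,u).
\]
Split $\Gamma=\Gamma_c+\Gamma_b$ according to the two kinds of update. For a deposition model $\Gamma_b=0$. A block update is a composition of at most $\ell^2$ nearest neighbor exchanges, and these preserve $\wt\pi$. Hence, for a companion,
\begin{equation}\label{eq:bc}
\wt\pi(\Gamma_bu)\le C_2\Lambda^{-1}\,\wt\pi(\Gamma_cu),
\end{equation}
with $C_2$ independent of $\Lambda$. If $\Gamma_bu$ and $\Gamma_cu$ are functions of $\om$ because $u(h+1)-u(h)$ is constant, the same bound holds with $\pi$ in place of $\wt\pi$.

\subsection{The basic coupling}

Attach two Poisson processes of points $(t,y)\in(0,\infty)^2$ to each column $i\in\Zb_N$. At a point of the first, the column grows if $y\le p(\om_i,\om_{i+1})$. At a point of the second, it drops if $y\le q(\om_i,\om_{i+1})$. Block updates have their own Poisson clocks, marked with orderings. In the \emph{basic coupling} all processes use the same clocks, whatever their numbers of particles.

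Let $D=h-h'$ be the difference of two coupled height functions, so that $D_i-D_{i-1}=\om_i'-\om_i$. For $z\in\Zb+\frac12$, the site $i$ is an \emph{up-crossing} of level $z$ if $D_{i-1}<z<D_i$. It is a \emph{down-crossing} if $D_{i-1}>z>D_i$. Crossings are the second class particles of the pair, with their signs.

The window of a column update consists of the two adjacent sites. No update changes the two heights that bound its window.

\begin{lm}\label{lm:basic}
After an update, one of the following holds on its window.
\begin{itemize}
\item[(i)] $D$ is monotone.
\item[(ii)] The update is a column update. The middle value of $D$ is a strict maximum that has not increased, or a strict minimum that has not decreased.
\end{itemize}
Consequently, each crossing in the window after the update is matched by a crossing in the window before it, with the same level and direction.
\end{lm}

\begin{proof}
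After a block update the two configurations are ordered on the window, so (i) holds.

Suppose a column update increases $D_i$. Then $h_i$ grows alone or $h_i'$ drops alone. By attractivity, either event requires $\om_i>\om_i'$ or $\om_{i+1}<\om_{i+1}'$. So a neighboring value of $D$ was strictly larger than $D_i$, and $D_i$ does not become a strict maximum. Decreases are treated in the same way.

In case (i), the two bounding values force a matching crossing. In case (ii), the same site was a matching crossing.
\end{proof}

It follows that the basic coupling preserves the order $h\le h'$ of heights and the order $\om\le\om'$ of configurations. For equal particle numbers, $\max D$ cannot increase and $\min D$ cannot decrease. In particular $\Delta$ is nonincreasing in time.

\section{Vertical growth: the upper bound}\label{sc:up}

In Sections \ref{sc:up}--\ref{sc:coal} the process is a monotone system.

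\subsection{A monotone martingale}

We have $L\bar h=\bar r:=N^{-1}\sum_xr_x$. Let $v=v_K=\pi(\bar r)$, and let $F$ be the solution on $\Omega_K$ of $LF=v-\bar r$ that vanishes at the configuration with heights $h_i^\flat=-\lceil\vr i\rceil$. Put
\[
\Psi(h)=\bar h+F(\om).
\]
Then $\Psi(h(t))-vt$ is a martingale. In equilibrium its increment over a time $t$ has variance $t\,\pi(\Gamma\Psi)$. This increment differs from $J(t)-vt$ by an amount that is bounded in $t$. Hence
\begin{equation}\label{eq:sig}
\sigma^2=\pi(\Gamma\Psi).
\end{equation}
So far monotonicity has not been used. The function $F$ is rotation invariant, since the solution with a given mean is unique.

Up to an additive constant, $\Psi(h)$ is the limit of $\Ev_h\bar h(t)-vt$. So $\Psi$ is nondecreasing in $h$, and $\Psi(h+1)=\Psi(h)+1$. Therefore
\begin{equation}\label{eq:lip}
\min(h-h')\le\Psi(h)-\Psi(h')\le\max(h-h').
\end{equation}
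Taking $h'=h^\flat$ gives
\begin{equation}\label{eq:minmax}
\min\wt h-1\le\Psi(h)\le\max\wt h+1 .
\end{equation}
In particular $|F|\le\|\om\|+1$, and $\|F\|_2\le CN^{1/2}$.

\subsection{Integration by parts}

\begin{pr}\label{pr:up}
Uniformly for $\vr$ in a compact subinterval of $(0,\omax)$, we have $\sigma^2\le CN^{-1/2}$.
\end{pr}

\begin{proof}
We have $\pi(\Gamma\bar h)\le C/N$ and $\pi(\Gamma F)=2\pi(F(\bar r-v))$. By Lemma \ref{lm:eq}(b), $v-H(\vr)=O(1/N)$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
\Bigl|\pi\Bigl(F\sum_x(r_x-H(\vr))\Bigr)\Bigr|\le CN^{1/2}.
\end{equation}

Let $\psi(z)=z-\vr$. Write $r-H(\vr)$ as the sum over $1\le j\le\ell$ of the differences
\[
\Ev^\vr(r\mid\om_j,\dots,\om_\ell)-\Ev^\vr(r\mid\om_{j+1},\dots,\om_\ell).
\]
Translate the $j$th difference so that its first variable is $\om_0$, add the results, and subtract a suitable multiple of $\psi(\om_0)$. This gives a function $\phi(\om_0,\dots,\om_{\ell-1})$ with three properties:
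\begin{itemize}
\item it has $\mu$-mean zero in $\om_0$ when the other variables are fixed;
\item $\Ev^\vr(\om_0\phi)=0$;
\item $\sum_x\phi_x=\sum_x(r_x-H(\vr))$ on $\Omega_K$, where $\sum_x\psi_x=0$.
\end{itemize}
Acting on the first variable, define
\[
\wh\phi(z,\cdot)=\frac1{\mu(z)}\sum_{z'>z}\phi(z',\cdot)\mu(z'),
\]
and define $\wh\psi$ in the same way. The function $\wh\psi$ is the weight in \cite[Theorem 2.2]{BS07}. Both functions vanish when $z=\omax$. They have polynomial growth, because $\mu(z+1)/\mu(z)$ is eventually bounded away from one when $\omax=\infty$. Also
\[
\Ev^\vr\wh\phi=\Ev^\vr(\om_0\phi)=0,\qquad \Ev^\vr\wh\psi=\chi:=\Ev^\vr\psi^2>0,
\]
and, for all $z\in I$,
\[
\mu(z-1)\wh\phi(z-1,\cdot)=\mu(z)\,(\wh\phi+\phi)(z,\cdot),
\]
where both sides are zero at $z=0$. The same identity holds for $\psi$.

For $\alpha\in\Omega_{K-1}$, let $F_x(\alpha)$ be the value of $F$ after a particle is added at the first site at or to the right of $x$ that is not full. If $y\notin\{x,\dots,x+\ell-1\}$, the last identity and a change of variables give
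\begin{equation}\label{eq:ibp}
\pi_K\bigl(F\,[\phi_x\wh\psi_y-\wh\phi_x\psi_y]\bigr)=\zeta\,\pi_{K-1}\bigl(\wh\phi_x\wh\psi_y\,[F_x-F_y]\bigr).
\end{equation}
Here $\zeta=\Pv^\vr(\Omega_{K-1})/\Pv^\vr(\Omega_K)\le C$.

Now move the added particle once around the ring to the right. Each step raises the height function. So both $\Psi$ and $\bar h$ increase along the way, each by a total of one. Hence, for every $\alpha$,
\begin{equation}\label{eq:bv}
\sum_{x\in\Zb_N}|F_{x+1}-F_x|\le2 .
\end{equation}

Sum \eqref{eq:ibp} over all $x$ and $y$, and divide by $N$. The $\ell N$ excluded pairs cause an error of at most $C(\|F\|_2+1)\le CN^{1/2}$. Since $\sum_y\psi_y=0$, the left side becomes
\[
\pi\Bigl(F\sum_x\phi_x\cdot\frac1N\sum_y\wh\psi_y\Bigr)=\chi\,\pi\Bigl(F\sum_x\phi_x\Bigr)+O(N^{1/2}),
\]
by H\"older's inequality and Lemma \ref{lm:eq}(a). On the right side, \eqref{eq:bv} and summation by parts give, for every $y$,
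\[
\Bigl|\sum_x\wh\phi_x[F_x-F_y]\Bigr|\le2\max_{\text{arcs }A}\Bigl|\sum_{x\in A}\wh\phi_x\Bigr| .
\]
By Lemma \ref{lm:eq}(a), the right side is then $O(N^{1/2})$ as well. This proves \eqref{eq:goal}.
\end{proof}

\section{Second class particles and loss of memory}\label{sc:2nd}

Consider four processes in the basic coupling. The process $\xi$ has $K$ particles. The processes $\eta^0\le\eta^1\le\eta^2$ have $K$, $K+m$ and $K+2m$ particles, with $m\ge1$. Let $h^\xi,h^0,h^1,h^2$ be their heights, and put
\[
\Theta=h^0-2h^1+h^2,\qquad\Delta_0=\Delta(\xi(0),\eta^0(0)).
\]
The function $\Theta$ is periodic. It is the difference of two nondecreasing functions that each gain $m$ per period, so $\osc\Theta\le m$. Its average is $\bar\Theta=\bar h^0-2\bar h^1+\bar h^2$.

The next lemma is deterministic. It says that one surviving discrepancy keeps $\Theta$ from moving far.

\begin{lm}\label{lm:sturm}
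If $\xi(t)\le\eta^2(t)$ fails, then $|\bar\Theta(t)-\bar\Theta(0)|\le7\Delta_0+10m$.
\end{lm}

\begin{proof}
Let $D^j=h^\xi-h^j$. The values of $D^0$ always stay in their initial range, which has length $\Delta_0$. The function $D^j-D^0$ is nondecreasing and gains $jm$ per period. Thus $D^j$ oscillates by at most $\Delta_0+jm$ on any $N+1$ consecutive columns.

At time $t$, the function $D^2$ has a down-crossing $Y$ of some level $z_2$. At any such site $\xi>\eta^2\ge\eta^1$, so $D^1$ also decreases there. Since $D^1$ gains $m$ per period, it has an up-crossing $Z$ of some level $z_1$ with
\begin{equation}\label{eq:order}
Z<Y<Z+N .
\end{equation}

Follow $Y$ and $Z$ backward in time, using Lemma \ref{lm:basic} at each update. We check that \eqref{eq:order} can be kept. This is clear unless a single window contains $Y$ together with $Z$ or $Z+N$. In that case $D^1$ is not monotone on the window after the update, so case (ii) of Lemma \ref{lm:basic} holds for $D^1$. We can then leave $Z$ where it is. The site that matches $Y$ must be one where $D^1$ decreases. It is therefore the other site of the window, and $Y$ does not move either.

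At both times $0$ and $t$, with the corresponding positions of $Y$, we now have
\[
|D^2_Y-z_2|\le\Delta_0+2m,\qquad|D^1_Y-z_1|\le\Delta_0+m .
\]
Since $\Theta=-(D^0-2D^1+D^2)$, the value $\Theta_Y$ changes by at most
\[
\Delta_0+4(\Delta_0+m)+2(\Delta_0+2m)=7\Delta_0+8m .
\]
Finally, $|\Theta_Y-\bar\Theta|\le m$ at both times.
\end{proof}

\begin{pr}\label{pr:forget}
For every $\varepsilon>0$ there are $T_\varepsilon$ and $N_\varepsilon$ with the following property. If $N\ge N_\varepsilon$ and $t\ge T_\varepsilon N^{3/2}$, then for any initial state we can couple $\xi(t)$ with a $\pi$-distributed $\eta$ so that
\[
\Pv\{\Delta(\xi(t),\eta)>\varepsilon N^{1/2}\}\le\varepsilon .
\]
\end{pr}

\begin{proof}
Start $(\eta^0,\eta^1,\eta^2)$ from a stationary distribution of the finite chain on ordered triples. Its marginals are $\pi_K$, $\pi_{K+m}$ and $\pi_{K+2m}$. Let
\[
\kappa=v_K-2v_{K+m}+v_{K+2m}.
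\]
By Lemma \ref{lm:eq}(b) and the assumption on $H''$, there are $c,c_0>0$ such that
\begin{equation}\label{eq:kappa}
|\kappa|\ge c\,m^2/N^2\qquad\text{for }\ \tfrac14\varepsilon N^{1/2}\le m\le c_0N,\quad N\ge N_\varepsilon .
\end{equation}
Write $\bar h=\Psi-F$ for each of the three processes. Proposition \ref{pr:up} gives
\[
\Ev\bigl(\bar\Theta(t)-\bar\Theta(0)-\kappa t\bigr)^2\le C(N+tN^{-1/2}).
\]
Suppose $\|\xi(0)\|\le u$, so that $\Delta_0\le u+\|\eta^0(0)\|$. If $|\kappa|t\ge14u+20m$, then Lemma \ref{lm:sturm} and Chebyshev's inequality yield
\begin{equation}\label{eq:step}
\Pv\{\xi(t)\not\le\eta^2(t)\}\le C\,\frac{N+tN^{-1/2}}{(\kappa t)^2}.
\end{equation}
When $\xi(t)\le\eta^2(t)$, both $\xi(t)$ and $\eta^0(t)$ arise from $\eta^2(t)$ by removing $2m$ particles. Then $\Delta(\xi(t),\eta^0(t))\le2m$.

First let $N^{1/2}\le m\le c_0N$. Take $u=6m$ and $t=CN^2/m$ with $C$ large. By \eqref{eq:kappa}, \eqref{eq:step} and $\pi\{\|\om\|>m\}\le CN/m^2$, we get $\|\xi(t)\|\le3m$ with probability at least $1-CN/m^2$. If $m\ge c_0N/2$, the same conclusion holds with $u=K$ and $t=CN$, that is, for any initial state.

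Apply this successively with $m=2^k\lceil AN^{1/2}\rceil$, using a fresh triple each time. Let $k$ decrease from the largest value with $m\le c_0N$ down to $0$. After a total time of at most $CN^{3/2}$, we have $\|\xi\|\le3\lceil AN^{1/2}\rceil$ with probability at least $1-C/A^2$. Choose $A\ge1$ so that $C/A^2\le\varepsilon/2$.

Use \eqref{eq:step} once more, with $m=\lfloor\varepsilon N^{1/2}/2\rfloor$ and $t=TN^{3/2}$. Now $|\kappa|t\ge c\varepsilon^2TN^{1/2}$. For large $T$ the bound applies and is at most $\varepsilon/2$. Take $\eta=\eta^0$. Later times are covered because $\Delta$ is nonincreasing.
\end{proof}

\section{Vertical growth: the lower bound}\label{sc:low}

An attractive system cannot randomize the shape of its surface without also randomizing its level. The next proposition makes this quantitative.

\begin{pr}\label{pr:low}
There are $b,c_1>0$ such that the following holds, provided $\Lambda$ is large enough in the case of a companion. Suppose that at time $t$ one of these conditions is satisfied:
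\begin{itemize}
\item[(i)] the conclusion of Proposition \ref{pr:forget} holds with $\varepsilon=b$;
\item[(ii)] $\|P_t-\pi\|_{L^2\to L^2}\le c_1$.
\end{itemize}
Then $\sigma^2t\ge c_1N$.
\end{pr}

\begin{proof}
Let $g_i=\wt h_i-\Psi(h)$. This is a function of $\om$, and its law under $\pi$ does not depend on $i$. By \eqref{eq:lip},
\[
|g_i(\om)-g_i(\om')|\le\Delta(\om,\om').
\]
By exchangeability and Lemma \ref{lm:eq}, the difference $g_0-g_{\lfloor N/2\rfloor}=\wt h_0-\wt h_{\lfloor N/2\rfloor}$ has variance at least $cN$ and fourth moment at most $CN^2$. The Paley--Zygmund inequality gives a $b>0$ with $\pi\{|g_0|\ge6bN^{1/2}\}\ge8b$. We assume that
\[
\pi\{g_0\ge6bN^{1/2}\}\ge4b .
\]
In the other case the proof is the same, with maxima and decreasing events.

By Lemma \ref{lm:eq}(a), we can cover the ring by a fixed number $n$ of arcs $A_k$ with $\pi\{\osc_{A_k}g>bN^{1/2}\}\le b$. The constants $b$ and $n$ depend only on equilibrium, and not on $\Lambda$. For each $k$,
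\[
\pi\Bigl\{\min_{A_k}g\ge5bN^{1/2}\Bigr\}\ge3b .
\]

Suppose that $\sigma^2t<c_1N$, and let $X=\Psi(h(t))-\Psi(h(0))-vt$. If $c_1$ is small, the initial states $\om$ that satisfy
\begin{equation}\label{eq:good}
\Pv_\om\Bigl\{\min_{A_k}g(\om(t))\ge4bN^{1/2}\Bigr\}\ge2b\ \text{ for all }k,\qquad
\Pv_\om\{|X|>bN^{1/2}\}\le\tfrac12b^n
\end{equation}
have $\pi$-measure at least $1/2$. Indeed, under (i) the first condition holds for every $\om$. Under (ii) it fails on a set of measure at most $nc_1^2/b^2$. The second condition follows from $\Ev X^2=\sigma^2t$ and Markov's inequality.

Let $G$ be the set of height functions whose configuration satisfies \eqref{eq:good} and for which
\[
-3bN^{1/2}\le\Psi(h)+vt\le-2bN^{1/2}.
\]
Then $\wt\pi(G)\ge bN^{1/2}/3$. Consider the increasing events $E_k=\{\min_{A_k}\wt h(t)\ge0\}$. For $h\in G$, condition \eqref{eq:good} gives $\Pv_h(E_k)\ge b$. On the intersection of all the $E_k$ we have $\Psi(h(t))\ge-1$ by \eqref{eq:minmax}, and so $X>bN^{1/2}$. Telescoping the product, we obtain
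\begin{equation}\label{eq:neg}
\tfrac12b^n\le\prod_k\Pv_h(E_k)-\Pv_h\Bigl(\bigcap_kE_k\Bigr)
\le\sum_{k=2}^n\bigl[\Cov_h(\mathbf 1_{E_1\cap\dots\cap E_{k-1}},\mathbf 1_{E_k})\bigr]^-
\end{equation}
for every $h\in G$.

For bounded increasing functions $u$ and $u'$,
\[
\Cov_h\bigl(u(h(t)),u'(h(t))\bigr)=\Ev_h\int_0^t\Gamma(P_{t-s}u,P_{t-s}u')(h(s))\,ds .
\]
The functions $P_{t-s}u$ and $P_{t-s}u'$ are increasing, and a column update moves between comparable states. So the contribution of $\Gamma_c$ is nonnegative; this is Harris's inequality \cite{Ha}. For a deposition model it contradicts \eqref{eq:neg}.

For a companion, the negative part of the covariance is at most
\[
\tfrac12\,\Ev_h\int_0^t\bigl(\Gamma_bP_{t-s}u+\Gamma_bP_{t-s}u'\bigr)(h(s))\,ds .
\]
By the invariance of $\wt\pi$ and \eqref{eq:bc},
\[
\int\wt\pi(dh)\,\Ev_h\int_0^t\Gamma_bP_{t-s}u(h(s))\,ds\le\frac{C_2}\Lambda\int\wt\pi(dh)\,\Vv_h\,u(h(t)).
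\]
Each function in \eqref{eq:neg} has the form $u=\mathbf 1\{U\ge0\}$, where $U$ is the minimum of $\wt h$ over some set of columns. Let $U_1,U_2$ be the values of $U$ at time $t$ in two conditionally independent runs from the same $\pi$-distributed state. Summing over the integer shifts of the initial height gives
\[
\int\wt\pi(dh)\,\Vv_h\,u(h(t))\le\tfrac12\bigl(\Ev|U_1-U_2|+1\bigr)\le C\bigl(N^{1/2}+\sigma t^{1/2}\bigr)\le CN^{1/2}.
\]
Here we used $|U-\Psi|\le\|\om\|+1$, and $C$ does not depend on $\Lambda$. Integrating \eqref{eq:neg} over $G$ now gives $b^{n+1}/6\le Cn/\Lambda$. This is false for large $\Lambda$.
\end{proof}

We fix $\Lambda\ge C_2$ so large that Proposition \ref{pr:low} holds.

\begin{cor}\label{cr:low}
Every monotone system satisfies $cN^{-1/2}\le\sigma^2\le CN^{-1/2}$ and $\trel\ge cN^{3/2}$.
\end{cor}

\begin{proof}
Condition (i) holds at $t=T_bN^{3/2}$, which gives the lower bound on $\sigma^2$. The upper bound is Proposition \ref{pr:up}. Condition (ii) holds at a fixed multiple of $\trel$, so $\trel\ge cN/\sigma^2\ge cN^{3/2}$.
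\end{proof}

\section{Coalescence}\label{sc:coal}

\subsection{The layered coupling}

In the \emph{layered coupling}, all processes share the block clocks. The column clocks are indexed by pairs $(i,z)\in\{1,\dots,N\}\times\Zb$. Column $i$ uses the clocks $(i,z)$ while its height is $z$.

This coupling preserves the order $h\le h'$. If $h_i=h_i'$, the two columns use the same clocks and Lemma \ref{lm:basic} applies. If $h_i<h_i'$, only one of them moves at a time, and it moves by one unit. The law of the coupling is invariant under a common vertical shift.

For an ordered pair,
\[
M=\Psi(h')-\Psi(h)
\]
is a nonnegative martingale. Let $T=C_3N^{3/2}\log N$, with $C_3$ chosen in the next lemma, and define
\[
\Ic(h,h')=\Ev_{h,h'}\bigl(\sqrt{M(T)}-\sqrt{M(0)}\bigr)^2 .
\]
If $h^i\le h^{i+1}\le\dots\le h^k$, we can run all these surfaces together. The values of $M$ add up, so the triangle inequality in Euclidean space gives
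\begin{equation}\label{eq:sub}
\Ic(h^i,h^k)\le\sum_{j=i}^{k-1}\Ic(h^j,h^{j+1}).
\end{equation}

We first show that a large gap fluctuates. Recall that $R=C_1(N\log N)^{1/2}$.

\begin{lm}\label{lm:big}
If $C_3$ is large, the following holds. Let $h\le h'$ have configurations $\xi,\xi'$ with $\|\xi\|,\|\xi'\|\le R$, and suppose $8R\le M(0)\le16R$. Then $\Ic(h,h')\ge cR$.
\end{lm}

\begin{proof}
A \emph{free pair} consists of two processes with common block clocks and two independent families of the column clocks of the basic coupling. Until the two surfaces first touch, the layered pair has the law of a free pair.

For a free pair, let $X$ be the increment of $\Psi(h')-\Psi(h)$ since the starting time. Its jumps are at most $2\ell$. If the starting configurations $(\xi,\xi')$ are replaced by $(\eta,\eta')$ and the clocks are kept, then $X$ changes by at most
\begin{equation}\label{eq:insens}
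\Delta(\xi,\eta)+\Delta(\xi',\eta')
\end{equation}
at all times. This follows from \eqref{eq:lip} and Lemma \ref{lm:basic}.

Let $\tau$ be the first time that $|X|\ge R$ for the free pair started from $(\xi,\xi')$. We claim that $\Pv\{\tau\le T\}\ge1/2$. Suppose not. Restart the pair from $(\xi,\xi')$ at time $\tau$, and repeat this indefinitely. The waiting times are independent copies of $\tau$. So the number $n$ of restarts in $[0,T]$ satisfies $\Pv\{n\ge k\}\le2^{-k}$.

Use the same clocks to run a free pair $(\eta,\eta')$ with stationary marginals, without restarts. Let $X^*$ be its increment over $[0,T]$, and let $W$ be the supremum of $\|\eta(s)\|\vee\|\eta'(s)\|$ over that interval. Applying \eqref{eq:insens} between successive restarts gives
\[
|X^*|\le(n+1)(4R+2W).
\]
By Lemma \ref{lm:eq}(c) and $W\le K$, we have $\Ev W^4\le2R^4$. Hence $\Ev(X^*)^2\le CR^2$, with $C$ independent of $C_3$.

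On the other hand, $X^*$ is a martingale increment, and the column updates of the two processes occur at different times. By \eqref{eq:sig}, \eqref{eq:bc} and Corollary \ref{cr:low},
\[
\Ev(X^*)^2\ge2T\,\pi(\Gamma_c\Psi)\ge T\sigma^2\ge cC_3N\log N .
\]
For large $C_3$ this is a contradiction, and the claim is proved.

Comparison with $(\eta,\eta')$ also shows that, with probability at least $1-2N^{-20}$, the free pair satisfies $\|\xi(s)\|,\|\xi'(s)\|\le3R$ for all $s\le T$. On this event, the surfaces can touch only when $M\le6R$, by \eqref{eq:lip}. But $M>7R$ before time $\tau$. So with probability at least $1/3$, the martingale $M$ of the layered pair moves a distance $R$ from $M(0)$ by time $T$.

The function $y\mapsto(\sqrt y-\sqrt{M(0)})^2$ is convex. It is at least $R/70$ when $|y-M(0)|\ge R$. Optional stopping finishes the proof.
\end{proof}

\subsection{Stacking small gaps}

A small gap can be stacked on copies of itself when both of its surfaces are stationary. In this way Lemma \ref{lm:big} applies to gaps of any polynomial size.

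\begin{lm}\label{lm:stack}
Let $h^-\le h^+$ be random, with configurations $\om^-$ and $\om^+$ that both have distribution $\pi$. Suppose that $M\le R+\Delta(\om^-,\om^+)$ almost surely and that $a=\Ev M\ge N^{-3}$. Then $\Ev\,\Ic(h^-,h^+)\ge ca$.
\end{lm}

\begin{proof}
Let $n=N^6$. We build surfaces $h^0\le h^1\le\dots\le h^n$, with configurations $\om^j$. Start with $\om^0$ distributed as $\pi$. Given $h^0,\dots,h^j$, draw $h^{j+1}-h^j$ from the conditional law of $h^+-h^-$ given $\om^-=\om^j$. By induction, every $\om^j$ has distribution $\pi$. Each pair $(h^j,h^{j+1})$ has the law of $(h^-,h^+)$, up to a common shift. Let $M_j=\Psi(h^{j+1})-\Psi(h^j)$.

The event $G=\{\|\om^j\|\le R\text{ for all }j\}$ fails with probability at most $2N^{-14}$. Since $M_j\le R+K\le N^2$,
\[
\Ev\Bigl(\mathbf 1_G\sum_jM_j\Bigr)\ge na-2nN^{-12}\ge na/2 .
\]

On $G$ every $M_j$ is at most $3R$. Going up from the bottom, cut the stack into consecutive pieces, ending a piece as soon as its total reaches $8R$. Each completed piece has total between $8R$ and $11R$. There are at least $(11R)^{-1}\sum_jM_j-1$ of them. Apply Lemma \ref{lm:big} and \eqref{eq:sub} to each piece, and take expectations:
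\[
n\,\Ev\,\Ic(h^-,h^+)\ge cR\Bigl(\frac{na}{22R}-1\Bigr).
\]
Since $na\ge N^3$, the lemma follows.
\end{proof}

\begin{pr}\label{pr:mix}
Every monotone system satisfies $\tmix\le CN^{3/2}\log^3N$.
\end{pr}

\begin{proof}
Start a process $\xi$ from any state. By Proposition \ref{pr:forget}, at a time $CN^{3/2}$ it can be coupled with a $\pi$-distributed $\eta$ so that $\Delta(\xi,\eta)\le N^{1/2}$ with probability at least $7/8$. Call this time zero. Let $h^-$ be a height function of $\eta$, and put $h^+=h^-+\lceil N^{1/2}\rceil$. Choose the height function of $\xi$ so that $\min(h^\xi-h^-)=0$. With probability at least $7/8$,
\begin{equation}\label{eq:sand}
h^-\le h^\xi\le h^+ .
\end{equation}

Run the three surfaces in the layered coupling, with one modification. At each time $kT$, if $\min(h^+-h^-)\ge R$, lower $h^+$ by this minimum. This keeps the order $h^-\le h^+$. It does not affect the configurations, so $\om^-$ and $\om^+$ remain stationary.

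Let $M_k=\Psi(h^+)-\Psi(h^-)$ just after the modification at time $kT$, and let $a_k=\Ev M_k$. By \eqref{eq:lip},
\[
M_k\le R+\Delta(\om^-,\om^+)\le N^2 .
\]
The sequence $a_k$ is nonincreasing, and $a_k-a_{k+1}$ is the expected amount by which $h^+$ is lowered at time $(k+1)T$. Each lowering is by at least $R$. Hence
\begin{equation}\label{eq:fail}
\Pv\{h^+\text{ is ever lowered}\}\le a_0/R=o(1).
\end{equation}

Let $\gamma=1/\log N$ and $V_k=\Ev M_k^{1-\gamma}$. For $x>0$ and $y\ge0$, the weighted inequality of arithmetic and geometric means gives $(1-2\gamma)y+2\gamma\sqrt{xy}\ge y^{1-\gamma}x^\gamma$. This rearranges to
\[
y^{1-\gamma}\le x^{1-\gamma}+(1-\gamma)x^{-\gamma}(y-x)-\gamma x^{-\gamma}(\sqrt y-\sqrt x)^2 .
\]
Apply it to the martingale $M$ over one period of length $T$, with $x=M_k$. If $M_k=0$, the martingale stays at zero. Lowering $h^+$ only decreases $M$, and $M_k^{-\gamma}\ge e^{-2}$. So, as long as $a_k\ge N^{-3}$, Lemma \ref{lm:stack} gives
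\[
V_{k+1}\le V_k-c\gamma a_k .
\]
For such $k$, Jensen's inequality gives $V_k\le a_k^{1-\gamma}\le e^3a_k$. Therefore $V_{k+1}\le(1-c\gamma)V_k$. Since $V_0\le N$ and $a_k\le e^2V_k$, we have $a_k<N^{-3}$ for $k=\lceil C\log^2N\rceil$.

Both configurations have distribution $\pi$, so $F$ cancels in expectation and $a_k=\Ev(\bar h^+-\bar h^-)$. If $h^+\ne h^-$, then $\bar h^+-\bar h^-\ge1/N$. Thus $h^+=h^-$ at time $kT$ with probability at least $1-N^{-2}$.

The relation \eqref{eq:sand} persists unless $h^+$ is lowered. By \eqref{eq:fail}, we get $\xi(kT)=\om^-(kT)$ with probability at least $7/8-o(1)$. Since $kT\le CN^{3/2}\log^3N$, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:mix}, and of Theorem \ref{tm:var} for deposition models]
Combine Corollary \ref{cr:low}, Proposition \ref{pr:mix} and \eqref{eq:relmix}.
\end{proof}

\section{Lattice gases without attractivity}\label{sc:gas}

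Let $L$ generate a lattice gas, and let primes refer to its companion. We consider functions $u$ of the height for which $u(h+1)-u(h)$ is constant. These include all functions of $\om$, as well as $\Psi$ and $\Psi'$. Define
\[
\Dc(u)=\sum_{x\in\Zb_N}\pi\bigl([u(h^{x})-u(h)]^2\bigr),
\]
where $h^x$ results from exchanging $\om_x$ and $\om_{x+1}$.

Every transition is a composition of boundedly many such exchanges. By nondegeneracy, every exchange is a composition of boundedly many transitions or reversed transitions. As $\pi$ is uniform, it follows that
\begin{equation}\label{eq:equiv}
c\,\Dc(u)\le\pi(\Gamma u)\le C\,\Dc(u),\qquad c\,\Dc(u)\le\pi(\Gamma'u)\le C\,\Dc(u).
\end{equation}

\begin{lm}\label{lm:sector}
For such a function $u$ and any function $w$ of $\om$,
\[
\bigl|\pi\bigl(w\,(L'-L)u\bigr)\bigr|\le C\,\Dc(w)^{1/2}\,\Dc(u)^{1/2}.
\]
\end{lm}

\begin{proof}
The operator $L'-L$ is the sum over all windows of the matrix $Q'-Q$. Fix a window, and condition on the heights outside it and at its two ends. The configuration inside is then uniform, given its number of particles. By \eqref{eq:zero}, we may subtract the conditional means from both $u$ and $w$. The term of this window is therefore at most $C$ times the product of the two conditional standard deviations.

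Each conditional variance is at most $C$ times the conditional mean of the terms of $\Dc$ that belong to the window. Sum over the windows and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:rel}]
Let $s_0=\trel'$, and let $u$ be a function of $\om$ with $\pi(u)=0$ and $\|u\|_2=1$. Put $y=\|P_{s_0}u\|_2$. Duhamel's formula gives, for any $w$ with $\|w\|_2=1$,
\[
\pi\bigl(w\,(P_{s_0}-P_{s_0}')u\bigr)=\int_0^{s_0}\pi\bigl((P'_{s_0-s})^*w\cdot(L-L')P_su\bigr)\,ds .
\]
A generator and its adjoint have the same Dirichlet form. So \eqref{eq:equiv} and the energy identity give
\[
\int_0^{s_0}\Dc\bigl((P_s')^*w\bigr)\,ds\le C,\qquad\int_0^{s_0}\Dc(P_su)\,ds\le C(1-y^2).
\]
Since $\|P_{s_0}'u\|_2\le1/2$, Lemma \ref{lm:sector} yields
\[
y\le\tfrac12+C(1-y^2)^{1/2}.
\]
Hence $y\le1-c$, uniformly in $u$. By submultiplicativity, $\trel\le C\trel'$.

The argument is symmetric in $L$ and $L'$, so also $\trel'\le C\trel$. The bounds on $\trel'$ are given by Corollary \ref{cr:low}, Proposition \ref{pr:mix} and \eqref{eq:relmix}.
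\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:var} for lattice gases]
Lemma \ref{lm:sector} with $w=1$ and $u=\bar h$ shows that $v=v'$. So $L\Psi=L'\Psi'$. The difference $w=\Psi-\Psi'$ is a function of $\om$, and it satisfies $Lw=(L'-L)\Psi'$. By \eqref{eq:equiv} and Lemma \ref{lm:sector},
\[
c\,\Dc(w)\le-\pi(w\,Lw)\le C\,\Dc(w)^{1/2}\,\Dc(\Psi')^{1/2}.
\]
Thus $\Dc(\Psi)\le C\,\Dc(\Psi')$, and the reverse inequality follows by symmetry. By \eqref{eq:sig} and \eqref{eq:equiv}, the constants $\sigma^2$ of the two systems are comparable. Corollary \ref{cr:low} completes the proof.
\end{proof}

\end{document}
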